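# The Jantzen sum formula for Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the determinant of the contravariant form on every weight space of the Kostant lattice of every integrable highest weight module of a symmetrizable Kac–Moody algebra. This extends Jantzen's sum formula beyond finite type and yields a strong linkage principle. For $\widehat{\mathfrak{sl}}_m$ at level $k\ge2$, all Weyl modules are simple in characteristic $p$ if and only if $p\equiv\pm1 \pmod{k+m}$. In indefinite type, the Gabber–Kac theorem fails in every positive characteristic.

## 1. Introduction

### 1.1. Setting

Let $\mathfrak g$ be the Kac–Moody algebra over $\mathbb Q$ of a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in I}$. We use the following notation.

- $e_i,f_i,h_i$ are the Chevalley generators, and $\sigma$ is the anti-involution exchanging $e_i$ and $f_i$.
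- $P\supset Q$ are the weight and root lattices. The simple roots are linearly independent, and the $h_i$ are part of a basis of the dual of $P$.
- $W$ is the Weyl group, and $w\cdot\xi=w(\xi+\rho)-\rho$.
- $m_\alpha=\dim\mathfrak g_\alpha$, and $R=\prod_{\alpha>0}(1-e^{-\alpha})^{m_\alpha}$.
- The invariant form is normalized so that the numbers $d_i=(\alpha_i,\alpha_i)/2$ are coprime positive integers.

Let $U_{\mathbb Z}$ be the Kostant form, and put $\mathfrak g_{\alpha,\mathbb Z}=\mathfrak g_\alpha\cap U_{\mathbb Z}$. Let $D_\alpha\in\mathbb Q_{>0}$ be the absolute value of the determinant of the invariant pairing between $\mathfrak g_{\alpha,\mathbb Z}$ and $\mathfrak g_{-\alpha,\mathbb Z}$. It is $W$-invariant, and equals $2/(\alpha,\alpha)$ for real $\alpha$.

Fix a prime $p$, with valuation $\nu_p$, and put $\mathbb F=\mathbb F_p$. For dominant $\lambda$, let $V_{\mathbb Z}(\lambda)=U_{\mathbb Z}v_\lambda$ be the Kostant lattice in the simple $\mathfrak g$-module of highest weight $\lambda$. The *Weyl module* is $V(\lambda)=V_{\mathbb Z}(\lambda)\otimes\mathbb F$, and $L(\lambda)$ is its simple quotient. All modules are weight modules.

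Let $V(\lambda)^j$ be the image in $V(\lambda)$ of $\{u:\langle u,V_{\mathbb Z}(\lambda)\rangle\subset p^j\mathbb Z\}$, where $\langle\,,\rangle$ is the contravariant form. Then $V(\lambda)^1$ is the maximal submodule. The theory of elementary divisors gives
$$J_\lambda:=\sum_{j\ge1}\operatorname{ch}V(\lambda)^j=\sum_\xi\nu_p\bigl(\det\langle\,,\rangle|_{V_{\mathbb Z}(\lambda)_\xi}\bigr)e^\xi .$$
Thus $V(\lambda)$ is simple exactly when $J_\lambda=0$.

### 1.2. Earlier results

In finite type, $J_\lambda$ is given by the sum formula of Jantzen, proved for all $p$ by Andersen [J, II.8.19]. The classical proofs use the longest element of $W$.

In affine type, the known determinant formulas concern basic representations.

- De Concini, Kac and Kazhdan [DKK] decided their simplicity modulo $p$ in types ADE.
- Brundan and Kleshchev [BK] computed the determinants, including the twisted types.
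- Tsuchioka [T] computed the quantum determinants in the untwisted ADE types.

The recent papers [GL, MZ] on lattice vertex algebras also concern level one.

At higher level, Mathieu [M] showed that Steinberg modules are reducible. Lai [La] constructed homomorphisms between Weyl modules and so found many reducible ones. Jointly with Wang, he conjectured a strong linkage principle [La, Conjecture 6.1]. His method does not prove that any Weyl module is simple. Dhillon and Losev [DL] recently determined the affine Harish-Chandra centre when $p$ exceeds the Coxeter number. I know of no earlier sum formula at general level, or in indefinite type.

### 1.3. New results

Put $\chi(\xi)=\operatorname{sgn}(w)\operatorname{ch}V(w\cdot\xi)$ if $w\cdot\xi$ is dominant for some $w$, and $\chi(\xi)=0$ otherwise. For a root $\alpha>0$ and $n\ge1$, put
$$\varphi_{\alpha,n}(x)=D_\alpha\Bigl(\frac{(x,\alpha)}n-\frac{(\alpha,\alpha)}2\Bigr)^{m_\alpha}
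=D_\alpha\Bigl(\frac{|x|^2-|x-n\alpha|^2}{2n^2}\Bigr)^{m_\alpha}.\tag{1}$$
This is unchanged if the invariant form is rescaled. For real $\alpha$ it equals $(\langle x,\alpha^\vee\rangle-n)/n$.

**Theorem A (sum formula).** For every symmetrizable $\mathfrak g$, every dominant $\lambda$ and every prime $p$,
$$
\begin{aligned}
J_\lambda={}&\sum_{\alpha>0\ \mathrm{real}}\ \sum_{0<n<\langle\lambda+\rho,\alpha^\vee\rangle}\nu_p\bigl(\langle\lambda+\rho,\alpha^\vee\rangle-n\bigr)\,\chi(\lambda-n\alpha)\\
&+\sum_{\alpha>0\ \mathrm{imaginary}}\ \sum_{n\ge1}\nu_p\bigl(\varphi_{\alpha,n}(\lambda+\rho)\bigr)\,\chi(\lambda-n\alpha).
\end{aligned}
$$
Equivalently, $J_\lambda=\sum c_{\lambda\mu}\chi(\mu)$ over dominant $\mu<\lambda$, where $c_{\lambda\mu}$ is the finite sum
$$c_{\lambda\mu}=\sum_{w\in W}\operatorname{sgn}(w)\sum_{\substack{\alpha>0,\ n\ge1\\ n\alpha=w\cdot\lambda-\mu}}\nu_p\bigl(\varphi_{\alpha,n}(w(\lambda+\rho))\bigr).\tag{2}$$

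The formula determines its own constants. Every positive imaginary root is conjugate to a root $\alpha$ with $-\alpha$ dominant. The equation $c_{0,-\alpha}=0$ then expresses $\nu_p(D_\alpha)$ in terms of roots of smaller height.

Call the passage from $\xi$ to $\xi-n\beta$, with $\beta>0$ and $n\ge1$, a *$p$-step* if either

- $\beta$ is real and $\langle\xi+\rho,\beta^\vee\rangle\equiv n\pmod p$, or
- $\beta$ is imaginary and $(\xi+\rho,\beta)\equiv n(\beta,\beta)/2\pmod p$.

This is the Kac–Kazhdan condition read modulo $p$.

In untwisted affine type, let $r$ be the rank of the finite root system and $s\in\{1,2,3\}$ its lacing number. Let $D$ be the Gram determinant of its coroot lattice when long roots have square length $2$. Thus $D=r+1,\,4,\,2^r,\,4,\,3,\,2,\,1,\,4,\,3$ in types $A_r,B_r,C_r,D_r,E_6,E_7,E_8,F_4,G_2$, and $s\mid D$. For $\lambda$ of level $k$, put $\kappa=k+h^\vee$.

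**Theorem B (strong linkage).** Let $L(\mu)$ be a composition factor of $V(\lambda)$. Suppose that $\nu_p(D_\alpha)=0$ for all positive imaginary roots $\alpha\le\lambda-\mu$. Then $\mu$ is reached from $\lambda$ by $p$-steps.

In untwisted affine type the hypothesis holds whenever $p\nmid D$. If also $p\nmid\kappa$, real steps suffice.

The hypothesis cannot be omitted; see §5.

**Theorem C (simplicity).** Let $\mathfrak g$ be untwisted affine, and let $\lambda$ be dominant of level $k$.

1. If $p\nmid D$ and $p\equiv\pm1\pmod{s\kappa}$, then $V(\lambda)$ is simple.
2. Among primes $p\nmid\kappa D$, the simplicity of $V(\lambda)$ depends only on $p$ modulo $s\kappa$.
3. For $\widehat{\mathfrak{sl}}_m$ and $k\ge2$, all Weyl modules of level $k$ are simple if and only if $p\equiv\pm1\pmod{k+m}$.
4. For $\widehat{\mathfrak{sl}}_2$ and $p\nmid10$, the module $V(3\Lambda_0)$ is simple if and only if $p\equiv\pm1\pmod5$.

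So the Weyl–Kac formula gives $\operatorname{ch}L(\lambda)$ for a set of primes of positive density. Unlike in finite type, it can also fail for a set of positive density.

**Theorem D (Gabber–Kac fails modulo $p$).** Let $\mathfrak g$ be indecomposable of indefinite type. For every prime $p$, some imaginary root has $\nu_p(D_\alpha)\ne0$. The contragredient Lie algebra over $\mathbb F_p$ has a root multiplicity smaller than in characteristic zero, and it is not defined by the Serre relations.

Theorem D concerns Lie algebras. It does not decide the analogous problem for groups studied in [Ma].

### 1.4. Method

The starting point is the key idea of [T, §2], which follows [BK, §5]. One replaces an integral basis by a unitriangularly related basis of monomials. The Gram matrix then becomes a reference Gram matrix times symmetric powers of small matrices.

In [T] this is applied to the Fock space inside the basic representation. In §2 we apply it to the leading term of the form on a Verma module, which gives the exact integral Verma determinant.

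To pass to Weyl modules, §3 proves a vanishing theorem that replaces the use of the longest element. Canonical bases were used for Kempf vanishing in finite type by Woodcock [W] and Ryom-Hansen [RH]. Section 4 then uses Euler characteristics of torsion groups, an idea found in finite type in [AK], together with Jantzen's device of deforming the highest weight.

## 2. The integral Verma determinant

Let $\mathcal P$ be the Kostant partition function. Let $\det_\beta(\eta)$ be the Gram determinant of the contravariant form on the lattice $U^-_{\mathbb Z,-\beta}v_\eta$ in the Verma module of highest weight $\eta$. It is a polynomial in $\eta$.

**Proposition 2.1.** $\displaystyle\det\nolimits_\beta(\eta)=\pm\prod_{\alpha>0}\prod_{n\ge1}\varphi_{\alpha,n}(\eta+\rho)^{\mathcal P(\beta-n\alpha)}$.

*Proof.* Kac and Kazhdan [KK, Theorem 1] prove this up to a nonzero constant. It therefore suffices to compare the terms of top degree in $\eta$.

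Choose a basis of each $\mathfrak g_{-\alpha,\mathbb Z}$ and order the union of these bases. We use the integral PBW theorem [Ro, §2], due to Garland [G] and Mitzman [Mi] in affine type. It provides, for each basis vector $x$, elements $x^{[n]}\in U^-_{\mathbb Z}$ with these properties:

- $x^{[n]}$ has weight $n\operatorname{wt}x$;
- $x^{[n]}-x^n/n!$ has PBW degree less than $n$;
- the ordered products $\prod x^{[N_x]}$ form a $\mathbb Z$-basis of $U^-_{\mathbb Z}$.

The transition to the monomials $x^{(N)}=\prod x^{N_x}/N_x!$ is unitriangular, so we may compute the determinant in these monomials.

The pairing of monomials of PBW degrees $a$ and $b$ has degree at most $\min(a,b)$ in $\eta$. Indeed, each Cartan factor uses at least one raising and one lowering factor. When $a=b$, the part of degree $a$ is the pairing on $\operatorname{Sym}^a\mathfrak n^-$ induced by the forms
$$(\eta,\alpha)G_\alpha\ \text{ on }\mathfrak g_{-\alpha},\qquad G_\alpha=\bigl((\sigma x,x')\bigr)_{x,x'},\qquad|\det G_\alpha|=D_\alpha.$$
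The matrix of leading terms of the rows is thus block triangular. So the top-degree term of $\det_\beta$ is the Gram determinant of this form on $\operatorname{Sym}(\mathfrak n^-)_{-\beta}$.

As reference form, take the one for which the vectors $x$ are orthonormal. Its Gram matrix is diagonal, with entries $1/\prod_xN_x!$. Our Gram matrix is this one times the matrix induced on $\operatorname{Sym}(\mathfrak n^-)_{-\beta}$ by $\bigoplus_\alpha(\eta,\alpha)G_\alpha$.

For $x\in\mathfrak g_{-\alpha}$, exactly $\mathcal P(\beta-n\alpha)$ monomials have $N_x\ge n$. Hence the reference determinant is $\prod_{\alpha,n}n^{-m_\alpha\mathcal P(\beta-n\alpha)}$.

The determinant of the induced matrix is a character of $\prod_\alpha GL_{m_\alpha}$. Testing on diagonal matrices shows that it is $\prod_{\alpha,n}\det((\eta,\alpha)G_\alpha)^{\mathcal P(\beta-n\alpha)}$. Up to sign, the product of the two determinants is the top-degree term of the asserted formula. ∎

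## 3. A vanishing theorem

Write $U,U^\pm$ for the reductions of the Kostant forms modulo $p$. Let $U_i^+$ be the span of the $e_i^{(n)}$, and define $U_i^-$ similarly. Write $Y^\vee$ for the graded dual of $Y$, with the action twisted by $\sigma$. Ext groups are taken in categories of $P$-graded modules.

**Theorem 3.1.** If $\lambda,\mu$ are dominant, then $\operatorname{Tor}_n^{U^-}(\mathbb F,V(\lambda))_\mu=0$ for all $n\ge1$.

By the bar resolution, this Tor group is dual to $\operatorname{Ext}^n_{U^+}(\mathbb F_\mu,V(\lambda)^\vee)$. We prove that the latter vanishes.

### 3.1. A rank one lemma

Fix $i$. A *headless string* is a $U_i^+$-module obtained from a rank one Weyl module by factoring out its highest weight line.

Let $\mathcal Y_i$ be the class of $U$-modules $Y$ with weights $\le\lambda$ such that every sum $\bigoplus_nY_{\xi+n\alpha_i}$ is finite-dimensional. It contains $V(\lambda)^\vee$.

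**Lemma 3.2.** Let $N$ be a $U^+$-module. Suppose that, over $U_i^+$, it is a direct sum of modules with finite filtrations by headless strings. Then $\operatorname{Ext}^n_{U^+}(N,Y)=0$ for all $n\ge0$ and all $Y\in\mathcal Y_i$.

*Proof.* Let $B$ be the positive Borel subgroup of $SL_2$. Comparison of the standard bases shows that the headless string of highest weight $\ell$ is $V(\ell-1)\otimes\mathbb F_{-1}$ as a $B$-module.

All cohomology of $\mathcal O(-1)$ on $\mathbb P^1$ vanishes. By the tensor identity, $H^*(B,E\otimes\mathbb F_1)=0$ for every finite-dimensional $SL_2$-module $E$. Hence $\operatorname{Ext}^*_{U_i^+}(N,Y)=0$.

Let $M$ be the reduction modulo $p$ of the parabolic Verma module of highest weight $0$ for the minimal parabolic attached to $i$. By the integral PBW theorem, $U^-$ is free over $U_i^-$, and $M=U^-\otimes_{U_i^-}\mathbb F$. The tensor identity gives $Y^\vee\otimes M\cong U^-\otimes_{U_i^-}Y^\vee$.

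Dually, $Y\otimes M^\vee$ is coinduced from the $U_i^+$-module $Y$. Shapiro's lemma gives $\operatorname{Ext}^*_{U^+}(N,Y\otimes M^\vee)=0$. Now consider
$$0\to Y\to Y\otimes M^\vee\to Y'\to0 .$$
Here $Y'\in\mathcal Y_i$. We obtain $\operatorname{Hom}(N,Y)=0$ and $\operatorname{Ext}^n(N,Y)\cong\operatorname{Ext}^{n-1}(N,Y')$. Induction on $n$, for all $Y\in\mathcal Y_i$ at once, finishes the proof. ∎

### 3.2. Canonical bases

Let $\dot{\mathbf U}=\bigoplus_\xi\dot{\mathbf U}1_\xi$ be the modified quantized enveloping algebra over $\mathbb Q(q)$. Its canonical basis $\dot{\mathbf B}$ is a basis of its $\mathbb Z[q^{\pm1}]$-form. It is labelled by the crystal $\bigsqcup_\xi B(\infty)\otimes T_\xi\otimes B(-\infty)$.

We use the following facts, valid in all symmetrizable types. See [Lu, Chapters 23–25] and [K1], and the summary in [K2, §2].

**(C1)** The basis is partitioned into *left $i$-strings* $(b_0,\dots,b_\ell)$, of *length* $\ell$ and with *top* $b_0$. Modulo the span of longer left $i$-strings,
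$$f_ib_n\equiv[n+1]_i\,b_{n+1},\qquad e_ib_n\equiv[\ell-n+1]_i\,b_{n-1},$$
where $b_{-1}=b_{\ell+1}=0$.

**(C2)** The anti-involution $*$ fixing $e_i$ and $f_i$ permutes $\dot{\mathbf B}$. It sends $b\otimes t_\xi\otimes b'$ to $b^*\otimes t_{-\xi-\operatorname{wt}b-\operatorname{wt}b'}\otimes b'^*$.

It turns left strings into *right $i$-strings* $(c_0,\dots,c_\ell)$. We index these so that $c_n\in\dot{\mathbf U}1_{\eta-n\alpha_i}$, where $\langle\eta,h_i\rangle=\ell$. Then $c_0e_i^{(n)}\equiv c_n$ modulo longer right $i$-strings. The left and right crystal operators commute. The strings through $1_\xi$ have length $|\langle\xi,h_i\rangle|$.

**(C3)** The set $\dot{\mathbf B}^+$ of elements $u_\infty\otimes t_\xi\otimes b'$ is a basis of $\bigoplus_\xi\mathbf U^+1_\xi$, also integrally. It meets a left $i$-string in the empty set, the top alone, or the whole string.

We need two consequences of these facts.

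**(C4)** *The union of the left $i$-strings that meet $\dot{\mathbf B}^+$ is also a union of right $i$-strings.*

By the tensor product rule, this union is $\{\tilde f_i^{\,a}u_\infty\otimes t_\xi\otimes b'\}$. Indeed, that set is stable under $\tilde e_i$ and $\tilde f_i$, and the top of a string in it has $a=0$. The set is $*$-stable by (C2).

**(C5)** *The span $\mathcal I_i^\ell$ of the right $i$-strings of length at least $\ell$ is a left ideal.*

Apply $*$ and consider left strings. In an integrable module $M$, let $M_{\ge\ell}$ be the sum of the rank one isotypic components of highest weight at least $\ell$.

Suppose $M$ is the tensor product of an integrable highest weight module and an integrable lowest weight module. Then $M_{\ge\ell}$ is spanned by the strings of length at least $\ell$, by (C1). These tensor products define $\dot{\mathbf B}$ in the limit. Moreover, every weight vector of an integrable module generates a quotient of one of them [Lu, 23.3.10].

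Therefore the span of the left strings of length at least $\ell$ is $\{u:uM\subset M_{\ge\ell}\text{ for all integrable }M\}$. This is a right ideal, which proves (C5).

A *based subquotient* $X$ of $\dot{\mathbf U}1_\xi$ is a quotient of two left ideals, each spanned by a subset of $\dot{\mathbf B}$. By (C1), its basis is a union of left strings.

Take the integral span of this basis, put $q=1$ and reduce modulo $p$. Let $X^+$ be the $U^+$-submodule spanned by the basis elements lying in $\dot{\mathbf B}^+$. It is a subquotient of the free module $U^+1_\xi$. The operation $X\mapsto X^+$ takes based short exact sequences to exact sequences.

**Lemma 3.3.** Let $\ell=\langle\xi,h_i\rangle+2n$ with $0\le n\le\ell$. Let $X$ be a based subquotient of $\mathcal I_i^\ell1_\xi/\mathcal I_i^{\ell+1}1_\xi$. Then there is a based subquotient $Z$ of $\dot{\mathbf U}1_{\xi+n\alpha_i}$ with
$$\operatorname{Ext}^*_{U^+}(X^+,V(\lambda)^\vee)\cong\operatorname{Ext}^*_{U^+}(Z^+,V(\lambda)^\vee).$$

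*Proof.* Put $\eta=\xi+n\alpha_i$. By (C2) and (C5), right multiplication by $e_i^{(n)}$ is an isomorphism of left modules
$$\mathcal I_i^\ell1_\eta/\mathcal I_i^{\ell+1}1_\eta\longrightarrow\mathcal I_i^\ell1_\xi/\mathcal I_i^{\ell+1}1_\xi .$$
It sends each basis element $c_0$ to the basis element $c_n$, and sends left strings to left strings. Let $Z$ correspond to $X$.

If $c_0\in\dot{\mathbf B}^+$, then $c_0e_i^{(n)}\in\mathbf U^+1_\xi$, and so $c_n\in\dot{\mathbf B}^+$. Thus $Z^+$ embeds in $X^+$.

By (C4), these two modules meet the same left $i$-strings. By (C3), the basis of $X^+/Z^+$ therefore consists of whole left strings with their tops removed. Filtering by string length and using (C1) gives a $U_i^+$-filtration by headless strings.

This filtration is finite on each coset of $\mathbb Z\alpha_i$, because the weights are bounded below and the weight spaces are finite-dimensional. Lemma 3.2 now applies to $X^+/Z^+$. ∎

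### 3.3. Proof of Theorem 3.1

Put $Y=V(\lambda)^\vee$. Call a $U^+$-module $N$ *acyclic* if $\operatorname{Ext}^n_{U^+}(N,Y)=0$ for all $n\ge1$.

A module with no weight $\le\lambda$ is acyclic, because it has a free resolution with the same property. We prove the following claim.

> For every $\xi$ and every based subquotient $X$ of $\dot{\mathbf U}1_\xi$, the module $X^+$ is acyclic.

The claim holds when $\xi\not\le\lambda$. For $\xi\le\lambda$ we use induction on the height of $\lambda-\xi$. Put
$$K_i=\mathcal I_i^{\langle\xi,h_i\rangle+1}1_\xi,\qquad K=\sum_iK_i .$$

Let $X$ be a based subquotient of $K_i$, and filter it by the ideals $\mathcal I_i^\ell$. Lemma 3.3 applies to each nonzero layer, with $n>0$. So the corresponding layers of $X^+$ are acyclic by induction.

Only finitely many basis elements of $U^+1_\xi$ have weight $\le\lambda$. A sufficiently deep term of the filtration of $X^+$ therefore has no such weight, and is acyclic. Hence $X^+$ is acyclic.

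A based subquotient of $K$ has a finite filtration by based subquotients of the $K_i$. So the claim holds for all based subquotients of $K$.

If $\xi$ is not dominant, then $K=\dot{\mathbf U}1_\xi$, and we are done.

Suppose $\xi$ is dominant. Then $1_\xi\notin K$ by (C2). For $n>0$,
$$e_i^{(n)}1_\xi=1_{\xi+n\alpha_i}e_i^{(n)}\in\mathcal I_i^{\langle\xi,h_i\rangle+2n}1_\xi\subset K_i .$$
So there is an exact sequence
$$0\to K^+\to U^+1_\xi\to\mathbb F_\xi\to0 .$$
Since $K^+$ is acyclic and $U^+1_\xi$ is free, $\operatorname{Ext}^n(\mathbb F_\xi,Y)=0$ for $n\ge2$.

For $n=1$, we use the presentation of the Weyl module. The kernel of $U^-_{\mathbb Z}\to V_{\mathbb Z}(\lambda)$ is the left ideal generated by the $f_i^{(a)}$ with $a>\langle\lambda,h_i\rangle$ [Lu, 14.3.2 and 14.4.11]. None of the weights $\lambda-a\alpha_i$ is dominant. Hence $\operatorname{Tor}_1^{U^-}(\mathbb F,V(\lambda))_\xi=0$.

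Thus $\mathbb F_\xi$ is acyclic. For an arbitrary based subquotient $X$, the module $X^+$ has an acyclic submodule coming from $K$, with quotient $0$ or $\mathbb F_\xi$. This proves the claim. The acyclicity of $\mathbb F_\mu$ for dominant $\mu$ is the theorem. ∎

## 4. Proof of Theorem A

The modules $V(\lambda)^j$ are integrable, so $J_\lambda$ is $W$-invariant. It therefore has a unique expansion $\sum c_{\lambda\mu}\chi(\mu)$ over dominant $\mu<\lambda$.

Fix such a $\mu$. For a formal character $f$, let $\Phi(f)$ be the coefficient of $e^\mu$ in $Rf$. The Weyl–Kac formula gives $c_{\lambda\mu}=\Phi(J_\lambda)$. Note also that
$$|\lambda+\rho|^2-|\mu+\rho|^2=(\lambda-\mu,\lambda+\mu+2\rho)>0.\tag{3}$$

**Step 1: an Euler characteristic.** We work over $\mathbb Z_p$. Let $\bar U$ be the augmentation ideal of $U^-_{\mathbb Z_p}$. Let $X$ be a graded $U^-_{\mathbb Z_p}$-module with weights $\le\lambda$ and finitely generated weight spaces.

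The weight $\mu$ part of the bar complex of $X$ is
$$C_n(X)=(\bar U^{\otimes n}\otimes X)_\mu .$$
This is a bounded complex of finitely generated $\mathbb Z_p$-modules, and it is exact as a functor of $X$. When its homology is finite, put
$$\tau(X)=\sum_n(-1)^n\operatorname{length}H_n(C(X)).$$

The function $\tau$ is additive in short exact sequences. Suppose $X\subset X'$, that $\tau(X)$ is defined, and that $X'/X$ has finite weight spaces. Since $\sum_n(-\operatorname{ch}\bar U)^n=R$, we have
$$\tau(X')-\tau(X)=\Phi\Bigl(\sum_\xi\operatorname{length}(X'/X)_\xi\,e^\xi\Bigr).\tag{4}$$

**Step 2: an invariant of characters.** Let $L_0(\eta)$ denote the simple $\mathfrak g_{\mathbb Q_p}$-module of highest weight $\eta$. Let $\mathcal C$ consist of the $\mathfrak g_{\mathbb Q_p}$-modules such that

- the weight spaces are finite-dimensional and the weights are $\le\lambda$;
- every simple subquotient $L_0(\eta)$ satisfies $|\eta+\rho|^2=|\lambda+\rho|^2$.

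This class is closed under subquotients and duality. By the Casimir operator, it contains the Verma module of each such $\eta$.

Each module in $\mathcal C$ has a finite filtration whose factors are simple or have no weight $\ge\mu$ [Ka, Lemma 9.6].

The complex $C(X)$ is exact for $X\in\mathcal C$. For a Verma module this follows from freeness over $U^-$, since $\eta\ne\mu$ by (3). For $L_0(\eta)$ it follows by induction on the height of $\eta-\mu$, using such a filtration of the maximal submodule of the Verma module. The general case follows from the filtration.

Consequently $\tau$ is defined on every graded $U_{\mathbb Z_p}$-stable lattice $X$ in a module of $\mathcal C$, and on its dual lattice $X^\vee$. Put
$$\iota(X)=\tau(X)+\tau(X^\vee).$$

An inclusion of lattices $X\subset X'$ dualizes to $X'^\vee\subset X^\vee$, with the same colengths. So by (4), $\iota(X)$ depends only on $X\otimes\mathbb Q_p$.

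The function $\iota$ is also additive: intersect a lattice with a rational submodule, and pass to the quotient. It vanishes on modules with no weight $\ge\mu$. Hence $\iota(X)$ is a linear function of the multiplicities $[X\otimes\mathbb Q_p:L_0(\eta)]$ for $\mu\le\eta\le\lambda$.

**Step 3: reduction to Verma modules.** Let $V=V_{\mathbb Z}(\lambda)\otimes\mathbb Z_p$, and let $M(\eta)=U^-_{\mathbb Z_p}v_\eta$ be the Verma lattice.

By Theorem 3.1 and $\mu\ne\lambda$, the complex $C(V)\otimes\mathbb F$ is exact. So $C(V)$ is exact, and $\tau(V)=0$. Also $\tau(M(w\cdot\lambda))=0$, by freeness.

Apply (4) to the embedding $V\subset V^\vee$ given by the contravariant form. Step 2 and the Weyl–Kac formula then give
$$c_{\lambda\mu}=\tau(V^\vee)-\tau(V)=\iota(V)=\sum_w\operatorname{sgn}(w)\,\tau\bigl(M(w\cdot\lambda)^\vee\bigr).\tag{5}$$
Only the finitely many $w$ with $w\cdot\lambda>\mu$ contribute.

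**Step 4: deformation.** Fix such a $w$, and put $\gamma=w\cdot\lambda-\mu$. For $\eta\in P\otimes\mathbb Z_p$, let $C^\eta$ be the part of weight $\eta-\gamma$ in the bar complex of $M(\eta)^\vee$. Its terms are fixed free $\mathbb Z_p$-modules, and its differentials depend continuously on $\eta$.

Suppose $\det_\beta(\eta)\ne0$ for all $\beta\le\gamma$. Such $\eta$ are dense. The contravariant form then embeds $M(\eta)$ in $M(\eta)^\vee$ in all relevant weights. By (4) and Proposition 2.1,
$$\sum_n(-1)^n\operatorname{length}H_n(C^\eta)=\sum_{n\alpha=\gamma}\nu_p\bigl(\varphi_{\alpha,n}(\eta+\rho)\bigr).\tag{6}$$

Both sides of (6) are constant near $\eta=w\cdot\lambda$. For the right side, the factors are nonzero at that point by (1) and (3).

For the left side, the complex is rationally exact at that point by Step 2. Nearby, the ranks of the differentials cannot drop. They cannot rise either, because consecutive differentials compose to zero. The length of $H_n$ is the least valuation of a maximal nonzero minor of the differential into degree $n$. This valuation is locally constant.

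So (6) holds at $\eta=w\cdot\lambda$. Substituting it in (5) proves (2).

**Step 5: the two forms of the formula agree.** Put $x=\lambda+\rho$.

The positive imaginary roots form a $W$-stable set, and $\varphi_{w\beta,n}(wx)=\varphi_{\beta,n}(x)$. Substituting $\alpha=w\beta$ therefore turns the imaginary part of (2) into the coefficient of $\chi(\mu)$ in the second sum of Theorem A.

The coefficient of $\chi(\mu)$ in the first sum is $\sum\operatorname{sgn}(w)\nu_p(a-n)$. This sum runs over the triples $(\beta,n,w)$ such that $\beta>0$ is real, $0<n<a:=\langle x,\beta^\vee\rangle$, and $w(x-n\beta)=\mu+\rho$.

Pair $(\beta,n,w)$ with $(\beta,a-n,ws_\beta)$. Exactly one member of each pair has $\alpha:=w\beta>0$. In terms of that member, the pair contributes
$$\operatorname{sgn}(w)\,\nu_p\bigl((a-n)/n\bigr)=\operatorname{sgn}(w)\,\nu_p\bigl(\varphi_{\alpha,n}(wx)\bigr).$$
Every real term of (2) arises in this way. Indeed, (3) forces $0<n<\langle wx,\alpha^\vee\rangle$, and hence $w^{-1}\alpha>0$. ∎

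## 5. Proof of Theorem B

We first compute the imaginary terms in untwisted affine type. Normalize the form so that long roots have square length $2$.

By Garland's basis theorem [G], $\mathfrak g_{j\delta,\mathbb Z}$ is the finite coroot lattice tensored with $t^j$. Hence $D_{j\delta}=D$, and $\varphi_{j\delta,n}(\lambda+\rho)=D(j\kappa/n)^r$. Since $\prod_{jn=N}j/n=1$, the imaginary part of the sum formula is
$$\nu_p(D\kappa^r)\sum_{j,n\ge1}\chi(\lambda-jn\delta).\tag{7}$$
Returning to the normalization of §1 multiplies $D_{j\delta}$ by a power of $s$. As $s\mid D$, the hypothesis of Theorem B holds when $p\nmid D$.

Now let $\mathfrak g$ be arbitrary, and use induction on the height of $\lambda-\mu$. If $\mu\ne\lambda$, then $L(\mu)$ occurs in $V(\lambda)^1$. So it occurs in some $V(\eta)$ with $\eta<\lambda$ and $c_{\lambda\eta}\ne0$. It suffices to reach $\eta$ from $\lambda$.

By (2), we have $\eta=w\cdot\lambda-n\alpha$ for some $w,\alpha,n$ with $\nu_p(\varphi_{\alpha,n}(w(\lambda+\rho)))\ne0$. A reduced word for $w$ gives real $p$-steps from $\lambda$ to $\xi=w\cdot\lambda$. It remains to pass from $\xi$ to $\eta$.

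Suppose $\alpha$ is real. Then $p$ divides $\langle\xi+\rho,\alpha^\vee\rangle-n$ or $n$. The first case is a $p$-step. For the second, it suffices to subtract $p\alpha$ from an arbitrary weight $\xi'$ by real steps. Choose $1\le a\le p$ congruent to $\langle\xi'+\rho,\alpha^\vee\rangle$. Subtract $a\alpha$, and then $(p-a)\alpha$ if $a<p$. Both are $p$-steps.

Suppose $\alpha$ is imaginary. Then $\alpha\le\lambda-\mu$, so $\nu_p(D_\alpha)=0$. Hence $p$ divides $(\xi+\rho,\alpha)-n(\alpha,\alpha)/2$ or $n$. The first case is a $p$-step along $\alpha$. The second is a $p$-step along $p\alpha$, which is a root [Ka, Proposition 5.5].

In untwisted affine type with $p\nmid\kappa D$, the sum (7) vanishes. So $\alpha$ can be chosen real. ∎

**The hypothesis is needed.** Take $\widehat{\mathfrak{sl}}_3$, $p=3$ and $\lambda=\Lambda_0$. The Gram determinant in weight $\lambda-\delta$ is $3$, and no dominant weight lies strictly between $\lambda-\delta$ and $\lambda$. So $L(\lambda-\delta)$ is a composition factor. A $p$-step changes $|\xi+\rho|^2/2$ by a multiple of $p$, whereas subtracting $\delta$ changes it by $\kappa=4$.

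## 6. Proof of Theorem C

Keep long roots of square length $2$, and put $x=\lambda+\rho$. A bar denotes the finite part of a weight. On finite parts of weights of level $\kappa$, the group $W$ acts as $\bar W\ltimes\kappa\bar Q^\vee$.

Let $\mathcal V$ be the free abelian group on the integral points of the open fundamental alcove. For a finite weight $y$, put $[y]=\operatorname{sgn}(w)\,wy\in\mathcal V$ if $wy$ lies in that alcove. Put $[y]=0$ if $y$ lies on a wall.

A weight $y$ of level $\kappa$ is determined by $\bar y$ and $|y|^2$. We may therefore record $\chi(y-\rho)$ faithfully as $[\bar y]\,z^N$, where $N=(|x|^2-|y|^2)/2$.

For $t\in\{1,s\}$ and integers $n,n'$, define
$$F_t(n,n')=\sum[\bar x-n\beta],$$
where the sum runs over the finite roots $\beta$ with $2/(\beta,\beta)=t$ and $\langle\bar x,\beta^\vee\rangle\equiv n+n'\pmod{t\kappa}$.

We have $\langle x,(\beta+j\delta)^\vee\rangle=\langle\bar x,\beta^\vee\rangle+jt\kappa$. This number is positive exactly when $\beta+j\delta$ is a positive root. So Theorem A and (7) become
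$$J_\lambda=\sum_{t\in\{1,s\}}\ \sum_{n,n'\ge1}\nu_p(n')F_t(n,n')z^{nn'/t}+\nu_p(D\kappa^r)[\bar x]\sum_{j,n\ge1}z^{jn\kappa}.\tag{8}$$

The function $F_t$ has three symmetries.

- It is periodic modulo $t\kappa$ in each variable, because $t\beta=\beta^\vee\in\bar Q^\vee$.
- $F_t(-n,-n')=F_t(n,n')$, by replacing $\beta$ with $-\beta$.
- $F_t(n',n)=-F_t(n,n')$, because $s_\beta(\bar x-n\beta)\equiv\bar x-n'\beta\pmod{\kappa\bar Q^\vee}$.

*Proof of (1).* Let $p\equiv\epsilon=\pm1\pmod{s\kappa}$. The last term of (8) vanishes. Write $n=p^au$ and $n'=p^bu'$ with $p\nmid uu'$. The symmetries give
$$F_t(p^au',p^bu)=F_t(\epsilon^au',\epsilon^bu)=F_t(\epsilon^bu',\epsilon^au)=-F_t(p^au,p^bu').$$
Exchanging $u$ and $u'$ preserves $\nu_p(n')$ and $nn'$. Hence $J_\lambda=-J_\lambda$, so $J_\lambda=0$.

*Proof of (2).* Let $p\equiv p'\pmod{s\kappa}$ be primes not dividing $\kappa D$. Let $\pi$ be the automorphism of the group $\mathbb Q_{>0}$ that exchanges $p$ and $p'$ and fixes all other primes.

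Then $\pi(t)=t$. For positive integers $n$, we have $\pi(n)\equiv n\pmod{s\kappa}$ and $\nu_{p'}(\pi n)=\nu_p(n)$. So the substitution $z^N\mapsto z^{\pi N}$ transforms (8) for $p$ into (8) for $p'$. One series vanishes exactly when the other does.

*Proof of (3).* Here $s=1$, $D=m$ and $\kappa=k+m\ge m+2$. If $p\equiv\pm1\pmod\kappa$, then $p>m$, and part (1) applies.

Otherwise we exhibit a weight $\lambda$ for which the coefficient of $z^p$ in (8) is nonzero.

First suppose $p\ne\kappa$, so that $p\not\equiv0,\pm1\pmod\kappa$. The coefficient is $F_1(1,p)$. A point $\bar x-\beta$ can leave the closed alcove only if $\beta=\bar\alpha_i$ and $\langle x,h_i\rangle=1$ for some $i\in I$. The condition $\langle\bar x,\beta^\vee\rangle\equiv p+1\not\equiv1$ excludes this. So every nonzero term of $F_1(1,p)$ has positive sign.

Represent finite weights by integer $m$-tuples. A tuple lies on no wall exactly when its entries are distinct modulo $\kappa$. The four residues $0,1,p,p+1$ are distinct, and $2\le m\le\kappa-2$. So there is a set of $m$ residues that contains $0$ and $p+1$ but omits $1$ and $p$. Let $\bar x$ be a point of the open alcove with these residues.

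Take $\beta=\varepsilon_a-\varepsilon_b$, where $\bar x_a\equiv p+1$ and $\bar x_b\equiv0$. This root occurs in $F_1(1,p)$, and the entries of $\bar x-\beta$ are distinct modulo $\kappa$. Hence $F_1(1,p)\ne0$.

Now suppose $p=\kappa$. The roots occurring in $F_1(1,p)$ are the $\bar\alpha_i$ with $\langle\lambda,h_i\rangle=0$, and each contributes $-[\bar x]$. The last term of (8) contributes $(m-1)[\bar x]$. For $\lambda=(k-1)\Lambda_0+\Lambda_1$, the total is $[\bar x]\ne0$.

*Proof of (4).* Identify finite weights with integers. Then $\bar x=1$, $\kappa=5$, and the roots are $\pm2$. By parts (1) and (2), it suffices to prove reducibility for $p=3$ and $p=7$.

For $p=3$, the coefficient of $z^3$ is $F_1(1,3)=[3]\ne0$. For $p=7$, the coefficient of $z^{28}$ is
$$F_1(4,7)+F_1(2,14)+F_1(1,28)=[-7]+[-3]+[3]=[3]\ne0.\qquad∎$$

## 7. Proof of Theorem D

### 7.1. Some discriminant is not a unit

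Suppose that $\nu_p(D_\alpha)=0$ for every imaginary root. Summing over positive imaginary $\alpha$ and $n\ge1$, define
$$T=\sum m_\alpha e^{-n\alpha},\qquad T'=\sum m_\alpha\nu_p(n)e^{-n\alpha}.$$
Write $RT=\sum a_\gamma e^{-\gamma}$ and $RT'=\sum a'_\gamma e^{-\gamma}$. Put $N_\gamma=(\rho,\gamma)-(\gamma,\gamma)/2$.

Suppose $\gamma>0$ and $-\gamma$ is dominant. Since $J_0=0$, formulas (1) and (2) give
$$\nu_p(N_\gamma)\,a_\gamma=2a'_\gamma+r_\gamma,\tag{9}$$
where $r_\gamma$ collects the real terms.

The number $r_\gamma$ is bounded by a polynomial in $\operatorname{ht}\gamma$. Indeed, the contributing elements $\rho-w\rho$ are distinct lattice points between $0$ and $\gamma$. Each gives at most one real term, whose size is logarithmic in $\operatorname{ht}\gamma$.

The series $T$ and $T'$ are $W$-invariant. So under the dot action on $-\gamma$, the numbers $a_\gamma$ and $a'_\gamma$ are alternating, while $N_\gamma$ is invariant. If $a_\gamma\ne0$, the whole orbit of $\gamma$ lies in $Q_+$, and an element $\gamma_0$ of least height in it has $-\gamma_0$ dominant.

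For $\gamma\in pQ$ we have $p\mid N_\gamma$. Applying (9) to $\gamma_0$ therefore gives a constant $C$ such that
$$|a_\gamma|\le2|a'_\gamma|+C(1+\operatorname{ht}\gamma)^C\qquad(\gamma\in pQ_+).\tag{10}$$

Let $t_0>0$ be the radius of convergence of $\sum_{\alpha>0}m_\alpha t^{\operatorname{ht}\alpha}$. There is a positive root $\alpha$ with $(\alpha,\alpha)<0$, and $\bigoplus_{j\ge1}\mathfrak g_{j\alpha}$ is an infinite-dimensional free Lie algebra [Ka, Proposition 5.5, Theorem 5.6 and Corollary 9.12]. It grows exponentially, so $t_0<1$. Put $t_1=\sqrt{t_0}>t_0$.

For a tuple $\zeta=(\zeta_i)_{i\in I}$ of $p$-th roots of unity, let a subscript $\zeta$ denote the substitution $e^{-\alpha_i}=\zeta_it$. Then:

- $R_\zeta$ is holomorphic for $|t|<1$, by the denominator identity, and $R_\zeta(0)=1$.
- $R_\zeta$ has no zero for $|t|<t_0$, because its product converges there.
- $T'_\zeta$ and $T_\zeta+\log R_\zeta$ converge absolutely for $|t|<t_1$. Their imaginary terms all have $n\ge2$, and the number of real roots grows polynomially.

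By (10), the series
$$\sum_\zeta R_\zeta T_\zeta=p^{|I|}\sum_{\gamma\in pQ_+}a_\gamma t^{\operatorname{ht}\gamma}$$
converges for $|t|<t_1$. Hence $H=\sum_\zeta R_\zeta\log R_\zeta$ extends holomorphically to that disc.

Let $o_\zeta\ge0$ be the order of vanishing of $R_\zeta$ at $t_0$. The series $-\log R_{\mathbf 1}$ has nonnegative coefficients and radius of convergence $t_0$. By Pringsheim's theorem it is singular at $t_0$. So $o_{\mathbf 1}>0$.

Analytic continuation once around $t_0$ changes $H$ by $2\pi\sqrt{-1}\sum_\zeta o_\zeta R_\zeta$. This function must therefore vanish identically. But $\sum_\zeta o_\zeta R_\zeta(0)=\sum_\zeta o_\zeta>0$. This contradiction proves the first assertion.

### 7.2. The contragredient algebra

The contragredient algebra over $\mathbb F_p$ is obtained from the Chevalley relations by factoring out the largest $Q$-graded ideal that meets the Cartan subalgebra trivially. A Lie polynomial in the $e_i$ of degree $\alpha$ vanishes in it exactly when all its $(\operatorname{ht}\alpha-1)$-fold brackets with the $f_i$ vanish.

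So the multiplicity of $\alpha$ is the rank modulo $p$ of an integer matrix $\Gamma_\alpha$. Its rows are indexed by the Lie monomials $x$ in the $e_i$ of degree $\alpha$. Its columns are indexed by the monomials $y=[f_{i_1},[\dots,f_j]]$ of degree $-\alpha$. By invariance of the form, its entries are $\pm d_j(x,y)$. The same computation shows that $d_j(x,y)\in\mathbb Z$ for every $x\in\mathfrak g_{\alpha,\mathbb Z}$.

Suppose first that $p$ divides no $d_j$, and that $\Gamma_\alpha$ has rank $m_\alpha$ modulo $p$. Choose $m_\alpha$ monomials $x_a$ and $m_\alpha$ monomials $y_b$ such that $\det((x_a,y_b))$ is a unit at $p$.

The lattice $\mathfrak g_{\alpha,\mathbb Z}$ pairs $p$-integrally with the $y_b$. So the $x_a$ form a basis of $\mathfrak g_{\alpha,\mathbb Z}\otimes\mathbb Z_{(p)}$. By symmetry, the $y_b$ form a basis of $\mathfrak g_{-\alpha,\mathbb Z}\otimes\mathbb Z_{(p)}$. Hence $\nu_p(D_\alpha)=0$. By §7.1, the rank must therefore drop for some $\alpha$.

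Suppose instead that $p$ divides some $d_i$. The Dynkin diagram is connected and the $d_i$ are coprime. So there are adjacent $i,j$ with $p\mid d_i$ and $p\nmid d_j$. Then $p\mid a_{ji}$, so $\alpha_i+p\alpha_j$ is a root.

The Lie polynomials of this degree are the multiples of $(\operatorname{ad}e_j)^pe_i$. This element lies in $p!\,U_{\mathbb Z}$, so its row vanishes modulo $p$. The multiplicity again drops.

Finally, the Lie algebra given by the Serre presentation is defined over $\mathbb Z$ and has rational fibre $\mathfrak g$. Its root spaces modulo $p$ therefore have dimension at least $m_\alpha$. So it differs from the contragredient algebra. ∎
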